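\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}
\allowdisplaybreaks
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Po}{\mathcal{P}_{\Omega}}
\newcommand{\F}{\mathrm{F}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\di}{\diamond}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\X}{\mathcal{X}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Leave-One-Out Analysis for Implicit Regularization in\\ Matrix Completion with Factorizations of General Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study matrix completion by gradient methods on an unregularized product of $N\geq2$ factors, whose dimensions need not restrict the rank. It has been conjectured for $N=2$, and observed for $N\geq 3$, that a vanishing initialization selects the low rank solution. We prove exact recovery in this limit from $O(n\log n)$ random entries when the coherence and the spectrum are fixed. For $N=2$ the result covers rectangular matrices, every width, every generic initial direction and a constant step size, with explicit polynomial dependence on the parameters of the matrix. For $N\geq3$ it covers gradient flow from a random orthogonal initialization, provided the nonzero singular values are distinct. To our knowledge, this is the first such guarantee for deep matrix factorization. The proof uses a leave-one-out argument to construct a norm in which the sampling error of every matrix is small. The rest of the analysis is deterministic.
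\end{abstract}

\section{Introduction}

The recovery of a low rank matrix from a few of its entries is well understood when the algorithm is told to look for low rank. Cand\`es and Recht \cite{CR} showed that nuclear norm minimization succeeds for incoherent matrices. After a series of improvements, including \cite{DC}, the optimal sampling rate for this program was obtained in \cite{Hariri,Yan}. Nonconvex methods fix the rank and start from a carefully computed point. Their sharpest analyses rely on the leave-one-out technique \cite{MWCC,DC,WW,Zhang25,CLY}.

Experiments suggest that neither a penalty nor a rank constraint is needed. Gunasekar et al.\ \cite{Gun} found that gradient descent on a full-size product of two factors completes low rank matrices when it starts near zero. They conjectured that, as the initialization vanishes, the limit of gradient flow has minimum nuclear norm. Arora et al.\ \cite{ACHL} found that products of three or more factors do even better, and this \emph{deep matrix factorization} became a standard model for implicit regularization in neural networks. The conjecture fails for specially designed observations \cite{RC,LLL}. Recovery is known for commuting measurements \cite{Gun,ACHL} and, with two factors, under the restricted isometry property \cite{LMZ,SS,SSX,Wind}. Randomly sampled entries satisfy neither condition.

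In this paper, we consider the question for randomly sampled entries. Let $M\in\R^{n_1\times n_2}$ have rank $r$, let $\Po$ keep the entries in a random set $\Omega$ of density $p$, and put
\begin{equation}\label{eq:loss}
f(W_1,\dots,W_N)=\ell(W_N\cdots W_1),\qquad \ell(W)=\frac1{2p}\|\Po(W-M)\|_\F^2 .
\end{equation}
Let $W_\alpha(t)$ be the product at time $t$ of a gradient method for $f$, started at $\alpha$ times a fixed point. The problem is to decide whether a nearly linear number of samples ensures
\begin{equation}\label{eq:goal}
\lim_{\alpha\to0}\ \lim_{t\to\infty}W_\alpha(t)=M .
\end{equation}
The closest work is that of Ma and Fattahi \cite{MF}. For a positive semidefinite $M$ and the symmetric factorization $XX^T$, they show that gradient descent from a small initialization gets close to $M$ with $\wt O(nr^9)$ samples. In the overparameterized case their guarantee concerns a finite stopping time, and as far as we know their sampling rate grows with $\log(1/\alpha)$. There is a reason to expect such a dependence from any comparison of the trajectory with its leave-one-out copies. The trajectory waits near saddle points for a time that diverges as $\alpha\to0$, and two copies need not leave a saddle together.

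\subsection{Main Contributions}
Our starting point is the analysis of robust matrix completion by Wang and Wei \cite{WW}. They observe that the proximity of leave-one-out sequences survives any entrywise Lipschitz operation. A joint induction on an entrywise bound and a proximity bound then covers a whole class of thresholding functions. We apply this idea to entrywise products, and to all their compositions with the sampling matrix at once. This gives the following results, where $n=n_1+n_2$.
\begin{enumerate}
\item For $N=2$, we prove \eqref{eq:goal} when $p\gtrsim\kappa^4\mu^2r^5\log n/n$, for gradient flow and for gradient descent with a step size independent of $\alpha$. Thus the conjecture of \cite{Gun} holds in the standard model of matrix completion. When the width equals $r$, plain gradient descent from a small random point converges linearly to a general rectangular $M$. The guarantee in \cite{Zhang25} for this iteration needs a spectral initialization.
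\item For every $N\geq3$, we prove \eqref{eq:goal} for gradient flow when $p\geq C\mu^2\log n/n$. Here $M$ is square but otherwise need not be symmetric, and $C$ depends only on $N$ and on the relative gaps between the singular values. The order $\log n/n$ is necessary, since below it some row is unobserved.
\end{enumerate}
The proofs have three main ingredients.
\begin{itemize}
\item Lemma~\ref{lem:norm} constructs a norm that takes the place of the restricted isometry property. It does not refer to any algorithm, so one event serves all initializations and all times. Entrywise bounds for powers of the sampling matrix appear in \cite{JN}, tree-shaped products appear in \cite{BLM}, and building a norm from a bounded semigroup goes back to \cite{RS}.
\item For $N=2$, we use an initial power iteration and a splitting into signal and redundant parts, in the spirit of \cite{LMZ,SS,SSX}. A matrix inequality for the inverse Gram matrix then bounds the imbalance between the factors uniformly in $\alpha$.
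\item For $N\geq3$, we start from the equations of motion in \cite{ACH,ACHL} and show that the singular values are learned one at a time, a picture proposed in \cite{Gissin,LLL}. The key estimate is that the singular vectors already learned travel a negligible total distance.
\end{itemize}

\subsection{Assumptions and Notations}
Let $M=U\Sigma V^T$ be a compact SVD, with $\Sigma=\diag(\sigma_1,\dots,\sigma_r)$ in decreasing order and $\sigma_{r+1}=0$. After rescaling the factors and time, we may assume that $\sigma_r=1$. Then $\kappa=\sigma_1$ is the condition number.

\noindent\textbf{Assumption 1.} Every row of $U$ and of $V$ has Euclidean norm at most $\sqrt{\mu r/n}$.

\noindent\textbf{Assumption 2.} The indicators $\delta_{ij}$ of the events $(i,j)\in\Omega$ are independent with mean $p$.

\noindent\textbf{Remark 1.} For $n_1=n_2$, Assumption 1 is the usual incoherence condition up to a factor 2 in $\mu$. In general $\mu$ also absorbs the aspect ratio.

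We write $\|\cdot\|_2$ for the Euclidean and spectral norms, $\|\cdot\|_{2,\infty}$ for the largest row norm, and $\circ$ for the entrywise product. An error term $O(\cdot)$ or $o(\cdot)$ in a vector or matrix identity is measured in $\|\cdot\|_2$. ``With high probability'' means with probability $1-O(n^{-10})$.

\section{Matrix Completion with Unregularized Factorizations}
\subsection{Algorithm and Main Result for Depth Two}
Let $W_2\in\R^{n_1\times k}$ and $W_1\in\R^{k\times n_2}$, and stack them as $F=[W_2;W_1^T]\in\R^{n\times k}$. The algorithm is
\begin{equation}\label{eq:gd}
F_{t+1}=F_t-\eta\nabla f(F_t),
\end{equation}
and $W(t)$ denotes the product of the factors in $F_t$. Let $U_0,V_0$ contain the top $r$ singular vector pairs of $\Po(M)$, and put $\Psi=[U_0;V_0]/\sqrt2$. We call $F_0$ \emph{generic} if $\Psi^TF_0$ has rank $r$, and we then set $\chi=\|F_0\|_2/\sigma_r(\Psi^TF_0)$. The algorithm uses neither $r$ nor $\Psi$.

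\begin{theorem}\label{thm:two}
There are absolute constants $C_{\rm sample},C_{\rm init},C_1,c_{\rm step},c>0$ such that the following holds with high probability under Assumptions 1 and 2, provided
$$p\geq C_{\rm sample}\,\frac{\kappa^4\mu^2r^5\log n}{n}.$$
For every $k\geq r$, every $0<\eta\leq c_{\rm step}/(\kappa^4\mu r)$ and every generic $F_0$ with $\alpha:=\|F_0\|_2\leq(n\chi)^{-C_{\rm init}\kappa}$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\|W(T)-M\|_\F\leq\sqrt\alpha$ at $T=\lceil C_1\eta^{-1}\log(1/\alpha)\rceil$;
\item if $k=r$, then $\|W(t)-M\|_\F\leq\sqrt\alpha\,(1-c\eta)^{t-T}$ for all $t\geq T$;
\item if $\eta$ and $F_0/\alpha$ are fixed, then the iterates converge for all small $\alpha$, and \eqref{eq:goal} holds. The same is true for gradient flow.
\end{enumerate}
\end{theorem}

\noindent\textbf{Remark 2.} A Gaussian $F_0$ with $r\leq k\leq n$ has $\chi\leq n^{12}$ with high probability. Every $F_0$ with $F_0F_0^T\succ0$ is generic, and these are the initializations in the conjecture of \cite{Gun}. At our sampling rate $M$ is the unique completion of minimum nuclear norm \cite{Hariri}, so (iii) gives the conjectured limit. The initialization required here is smaller than the one in \cite{MF}.

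\subsection{Algorithm and Main Result for Larger Depth}
Now let $n_1=n_2$ and let all factors be square. For orthogonal matrices $Q_1,\dots,Q_N$, consider
\begin{equation}\label{eq:flow}
\dot W_j=-\nabla_{W_j}f,\qquad W_j(0)=\alpha Q_j,\qquad Q:=Q_N\cdots Q_1 .
\end{equation}

\begin{theorem}\label{thm:deep}
For every $N\geq3$ and $\gamma>0$ there are $C_{\rm deep},c_{\rm deep}>0$ with the following property. Suppose that Assumptions 1 and 2 hold, that $\sigma_i-\sigma_{i+1}\geq\gamma\sigma_1$ for $1\leq i\leq r$, and that
$$p\geq C_{\rm deep}\,\frac{\mu^2\log n}{n}.$$
Then with high probability the following holds whenever $\|U^TQV\|_2\leq c_{\rm deep}$. For every $\alpha\leq n^{-C_{\rm deep}}$, the flow \eqref{eq:flow} satisfies $\|W_\alpha(t)-M\|_\F\leq\sqrt\alpha$ at some $t\leq C_{\rm deep}\alpha^{2-N}$. Moreover, the flow converges for all small $\alpha$, and \eqref{eq:goal} holds.
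\end{theorem}

\noindent\textbf{Remark 3.} Independent Haar matrices $Q_j$ give $\|U^TQV\|_2=O(r\sqrt{\log n/n})$ with high probability. Since $r\leq1/\gamma$ and $p\leq1$, this is below $c_{\rm deep}$ if $C_{\rm deep}$ is large enough. So the theorem covers the standard random orthogonal initialization.

\section{Proof Outline}
For $D\in\R^{n_1\times n_2}$, define the symmetrization $\wh D$, and define $J$ and $\Phi$, by
$$\wh D=\begin{bmatrix}0&D\\D^T&0\end{bmatrix},\qquad J=\begin{bmatrix}I&0\\0&-I\end{bmatrix},\qquad\Phi=\frac1{\sqrt2}\begin{bmatrix}U\\V\end{bmatrix}.$$
Then $J\wh D=-\wh DJ$, $\Phi^T\Phi=I$, $\Phi^TJ\Phi=0$ and $\wh M=\Phi\Sigma\Phi^T-J\Phi\Sigma\Phi^TJ$. Let $H$ be the symmetrization of the matrix $(\delta_{ij}/p-1)$. The symmetrization of $-\nabla\ell(W)$ is
$$R(W)=\wh M-\wh W+H\circ(\wh M-\wh W).$$
All the randomness in the proofs is contained in the next lemma, which is proved in Section~\ref{sec:norm}.

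\begin{lemma}\label{lem:norm}
Let $\eps=C\sqrt{\mu^2r^3\log n/(np)}$ for a large absolute constant $C$, and suppose $\eps\leq1$. With high probability, every row and column contains at most $2np$ observations, and there is a norm $\|\cdot\|_\di$ on $\R^n$ such that, for all $x,y,z\in\R^n$ and $a\in\R^r$,
\begin{enumerate}[label=\textup{\textbf{N.\arabic*}}]
\item\label{N1} $\|x\|_2\leq\|x\|_\di=\|Jx\|_\di\leq\sqrt n\|x\|_2$, \ $\|x\|_\infty\leq8\sqrt{\mu r/n}\,\|x\|_\di$, \ and $\|\Phi a\|_\di=\|a\|_2$;
\item\label{N2} $\|(H\circ xy^T)z\|_\di\leq\eps\|x\|_\di\|y\|_\di\|z\|_\di$;
\item\label{N3} $\|(H\circ xy^T)z\|_2\leq\eps\min\{\|x\|_2\|y\|_\di,\ \|x\|_\di\|y\|_2\}\,\|z\|_\di$.
\end{enumerate}
\end{lemma}

We work on this event from now on. For $Y\in\R^{n\times r}$ let $\|Y\|_\di=\max_{\|a\|_2=1}\|Ya\|_\di$. For $E\in\R^{n\times n}$ let $\|E\|_\op$ be the operator norm on $(\R^n,\|\cdot\|_\di)$. If $E$ is symmetric, then $\|E\|_2\leq\|E\|_\op$, because $\|E\|_2$ is its spectral radius. Diagonalizing $P\succeq0$ and using \ref{N2} gives
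\begin{equation}\label{eq:low}
\|H\circ(YPY^T-JYPY^TJ)\|_\op=2\|H\circ YPY^T\|_\op\leq2\eps\tr(P)\|Y\|_\di^2 .
\end{equation}
For very small matrices, the following consequence of $p\geq1/n$ and \ref{N1} is enough:
\begin{equation}\label{eq:crude}
\|H\circ\wh D\|_\op\leq n^2\|D\|_2,\qquad\|R(W+D)-R(W)\|_\op\leq n^2\|D\|_2 .
\end{equation}
The next three lemmas handle the end of the trajectory. Their proofs are in Appendix~\ref{app}.

\begin{lemma}\label{lem:local}
There are absolute constants $c,C>0$ with the following property. Let $Y=[\bar U;\bar V]/\sqrt2$ satisfy $\|Y-\Phi\|_2\leq c$ and $\|Y\|_\di\leq b$, where $b\geq1$ and $\eps rb^2\leq c$. Then every $W=\bar UL\bar V^T$ with $L\in\R^{r\times r}$ satisfies
$$\tfrac14\|W-M\|_\F^2\leq\ell(W)\leq\|W-M\|_\F^2\leq C\|R(W)Y\|_\F^2 .$$
\end{lemma}

Call the step from $x$ to $x_+=x-\eta\nabla f(x)$ a \emph{descent step} if $f(x_+)\leq f(x)-\frac\eta2\|\nabla f(x)\|_\F^2$.

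\begin{lemma}\label{lem:descent}
For $N=2$, the step from $F$ to $F_+$ is a descent step if
$$\eta\left(\|R(W)\|_2+4n\max\{\|F\|_{2,\infty}^2,\|F_+\|_{2,\infty}^2\}\right)\leq1 .$$
\end{lemma}

\begin{lemma}\label{lem:loj}
Let $f\geq0$ be a polynomial, $\mathcal B$ a bounded set and $\rho>0$. There are $f_0,\theta,C>0$ such that gradient flow from any $x\in\mathcal B$ with $f(x)\leq f_0$ has total length at most $Cf(x)^\theta$. The same holds for gradient descent if every step from a point within distance $\rho$ of $x$ is a descent step.
\end{lemma}

We now state the induction hypotheses for $N=2$. With $R_t=R(W(t))$, the iteration is $F_{t+1}=(I+\eta R_t)F_t$. It commutes with right multiplication by an orthogonal matrix. So we may write $F_t=[G_t\ B_t]$, where $G_t$ has $r$ columns and $\Psi^TB_0=0$. When $A_t:=\Phi^TG_t$ is invertible, put
$$Y_t=G_tA_t^{-1}=\Phi+J\Phi K_t+Z_t,\qquad P_t=\tfrac12A_tA_t^T,\qquad B_t=G_t\Theta_t+\Xi_t,$$
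where the columns of $Z_t$ are orthogonal to $\Phi$ and $J\Phi$, and $\Phi^T\Xi_t=0$. Finally let
$$\lambda=\log(1/\alpha),\qquad t_0=\lceil\lambda/(20\kappa\eta)\rceil,\qquad\zeta=c_0/\kappa .$$
The constants are chosen in this order: first $C_1$, then a small $c_0$, then $C_{\rm sample},C_{\rm init},c_{\rm step}$. Implied constants in the proofs for $N=2$ do not depend on these choices. Note that $p\leq1$ forces $n\geq C_{\rm sample}\kappa^4r^5$.

\begin{theorem}\label{thm:ind}
Under the assumptions of Theorem~\ref{thm:two}, for $t_0\leq t\leq T$, and for all $t\geq t_0$ if $k=r$, the matrix $A_t$ is invertible and
\begin{subequations}
\begin{gather}
\|K_t\|_2+\|Z_t\|_\di\leq\zeta,\label{h:Y}\\
P_t\preceq\Sigma+c_0I,\qquad\|A_t^{-1}\|_2^2\leq1+(1-\eta)^{t-t_0}\alpha^{-4},\label{h:A}\\
\|B_t\|_2\leq n^{-2},\qquad\|\Xi_t\|_2\leq\alpha^{4/5},\label{h:B}\\
\|Y_t^TJY_t\|_2\leq\zeta^2.\label{h:J}
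\end{gather}
\end{subequations}
Moreover $f(F_{t_0})\leq2r\kappa^2$, and all steps in this range are descent steps.
\end{theorem}

\begin{proof}[\normalfont\textbf{Proof of Theorem~\ref{thm:two}}]
For $t\geq t_0+4\lambda/\eta$, \eqref{h:A} gives $\|R_tY_t\|_\F^2\leq2\|R_tG_t\|_\F^2\leq2\|\nabla f(F_t)\|_\F^2$. The product $W'$ of the factors in $[G_t\ G_t\Theta_t]$ satisfies $\|W'-W(t)\|_2\leq\sqrt n\|\Xi_t\|_2$. Apply Lemma~\ref{lem:local} to $W'$ and $Y_t$ with $b=2$, and return to $W(t)$ by \eqref{eq:crude}. This yields
$$f(F_t)\leq C\|\nabla f(F_t)\|_\F^2+Cn^6\|\Xi_t\|_2^2,\qquad\|W(t)-M\|_\F^2\leq Cf(F_t)+Cn^6\|\Xi_t\|_2^2 .$$
Hence $f(F_{t+1})\leq(1-c\eta)f(F_t)+\eta n^6\|\Xi_t\|_2^2$ for an absolute $c>0$. We have $f(F_{t_0})\leq1/\alpha$ and $n^6\|\Xi_t\|_2^2\leq\alpha^{3/2}$. A large absolute $C_1$ therefore gives $f(F_T)=O(\alpha^{3/2})$, which proves (i). If $k=r$, then $\Xi_t$ is absent and the recursion continues forever, which proves (ii).

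For (iii), \eqref{h:Y}--\eqref{h:B} and \ref{N1} give $\|F_T\|_2=O(\sqrt\kappa)$ and $n\|F_T\|_{2,\infty}^2=O(\kappa\mu r)$. Also $R_T\to0$ as $\alpha\to0$. So the condition of Lemma~\ref{lem:descent} holds on a ball around $F_T$ whose radius is independent of small $\alpha$. By Lemma~\ref{lem:loj}, the length of the trajectory after time $T$ is finite and tends to zero with $\alpha$. Together with (i), this gives \eqref{eq:goal}. For gradient flow, let $\eta\to0$ with $\alpha$ fixed. The iterates up to time $T$ are bounded and converge to the flow on $[0,C_1\lambda]$. So the flow satisfies the same bounds at time $C_1\lambda$, and Lemma~\ref{lem:loj} applies again.
\end{proof}

For larger depth we prove the following deterministic statement in Section~\ref{sec:deep}.

\begin{theorem}\label{thm:det}
For $N\geq3$ and $\gamma>0$ there are $\eps_0,C>0$ with the following property. Suppose that $\sigma_i-\sigma_{i+1}\geq\gamma\sigma_1$ for $i\leq r$, that $p\geq1/n$, and that some norm satisfies \ref{N1}--\ref{N3} with $\eps=\eps_0$. If $\|U^TQV\|_2\leq\eps_0$ and $\alpha\leq n^{-1/\eps_0}$, then $\|W_\alpha(t)-M\|_\F\leq\sqrt\alpha$ for some $t\leq C\alpha^{2-N}$.
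\end{theorem}

\begin{proof}[\normalfont\textbf{Proof of Theorem~\ref{thm:deep}}]
Take $c_{\rm deep}=\eps_0$. Since $r\leq1/\gamma$, Lemma~\ref{lem:norm} supplies the norm when $C_{\rm deep}$ is large, and Theorem~\ref{thm:det} gives the first claim. The flow conserves $W_{j+1}^TW_{j+1}-W_jW_j^T=0$, so $\|W_j\|_2^N=\|W\|_2$ for all $j$. At the time given by Theorem~\ref{thm:det}, the factors thus lie in a bounded set independent of $\alpha$, and $f\leq\alpha/p$. Lemma~\ref{lem:loj} now gives convergence and \eqref{eq:goal}.
\end{proof}

\section{Leave-One-Out Construction of the Norm}\label{sec:norm}
{\em As in \textup{\cite{WW}}, we propagate an entrywise bound and a proximity bound together. The difference is that the induction runs over algebraic expressions and not over the iterates of an algorithm.}

Put $\nu=\sqrt{\mu r/n}$, $L=\lceil\log_2n\rceil$ and $\mathsf T=64\nu^2H/\eps$. Thus $\mathsf T$ is $H$ divided by a large multiple of $\sqrt{nr\log n/p}$. Fix a $1/2$-net of the unit sphere of $\R^r$ with at most $5^r$ points. We define \emph{words} recursively. For $a$ in the net, $\Phi a/(4\nu)$ is a word of size 1. If $w$ and $w'$ are words of sizes $s$ and $s'$, then $\mathsf Tw$ is a word of size $s+1$, and $w\circ w'$ is a word of size $s+s'$. A word of size at most $2L$ has at most $4L$ symbols in prefix notation. So there are at most $(5^r+3)^{4L}=e^{O(r\log n)}$ such words.

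Let $\mathsf T^{(i)}$ be $\mathsf T$ with row and column $i$ set to zero, and let $w^{(i)}$ be the word $w$ evaluated with $\mathsf T^{(i)}$ in place of $\mathsf T$. Then $w^{(i)}$ is independent of row $i$ of $H$. The entries of that row are independent and centered, and their moduli and variances are at most $1/p$. We apply Bernstein's inequality conditionally on $w^{(i)}$ and take a union bound, noting that $\eps\leq1$ makes $np$ a large multiple of $r\log n$. With the matrix Bernstein inequality \cite{Tropp} for $H$, this shows that with high probability
\begin{equation}\label{eq:event}
\|\mathsf T\|_2\leq\tfrac1{10},\qquad|(\mathsf Tw^{(i)})_i|\leq\tfrac1{10}\|w^{(i)}\|_\infty
\end{equation}
for all $i$ and all words of size at most $2L$. The bound $2np$ in Lemma~\ref{lem:norm} is Chernoff's inequality.

\noindent\textbf{Step 1: The Bound For Short Words.} We claim that every word of size $s\leq2L$ satisfies
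\begin{equation}\label{eq:word}
\max\left\{\|w\|_\infty,\ \|w^{(i)}\|_\infty,\ \|w-w^{(i)}\|_2\right\}\leq2^{-s-1}\qquad\text{for all }i.
\end{equation}
For $s=1$ this is Assumption 1. For a product, the first two bounds are clear, and
$$\|w\circ w'-w^{(i)}\circ w'^{(i)}\|_2\leq\|w-w^{(i)}\|_2\|w'\|_\infty+\|w^{(i)}\|_\infty\|w'-w'^{(i)}\|_2\leq2^{-s-s'-1}.$$
For the word $\mathsf Tw$, let $u=2^{-s-1}$ and let $e_i$ be the $i$-th basis vector. Since $\mathsf T_{ii}=0$,
$$\mathsf Tw-\mathsf T^{(i)}w^{(i)}=\mathsf T(w-w^{(i)})+(\mathsf Tw^{(i)})_i\,e_i+w^{(i)}_i\,\mathsf Te_i .$$
By \eqref{eq:event} this vector has Euclidean norm at most $3u/10$. Also $|(\mathsf Tw)_i|\leq|(\mathsf Tw^{(i)})_i|+\|\mathsf T\|_2\|w-w^{(i)}\|_2\leq u/5$ for every $i$. Adding the two bounds gives $\|\mathsf T^{(i)}w^{(i)}\|_\infty\leq u/2$, and \eqref{eq:word} follows.

\noindent\textbf{Step 2: The Norm.} Let $\mathcal S$ be the union of the Euclidean unit ball and the words of size at most $L$. It lies in $[-1,1]^n$. By \eqref{eq:word}, words of size between $L+1$ and $2L$ lie in the Euclidean unit ball. That ball is preserved by $\mathsf T$ and by entrywise multiplication with any element of $[-1,1]^n$. Hence $\mathcal S$ is closed under $\mathsf T$ and $\circ$. Since $\mathsf TJ=-J\mathsf T$, so is $\pm\mathcal S\cup\pm J\mathcal S$, and by bilinearity so is the convex hull of this set. The hull is the unit ball of a $J$-invariant norm $|\cdot|_{\mathcal S}$ with
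$$\|x\|_\infty\leq|x|_{\mathcal S}\leq\|x\|_2,\quad|x\circ y|_{\mathcal S}\leq|x|_{\mathcal S}|y|_{\mathcal S},\quad|\mathsf Tx|_{\mathcal S}\leq|x|_{\mathcal S},\quad|\Phi a|_{\mathcal S}\leq8\nu\|a\|_2 .$$
The last bound loses a factor 2 in passing from the net to the sphere. Define
$$\|x\|_\di=\max\{\|x\|_2,\ |x|_{\mathcal S}/(8\nu)\}.$$
Then \ref{N1} holds. We have $(H\circ xy^T)z=\eps(8\nu)^{-2}\,x\circ\mathsf T(y\circ z)$, and
$$|x\circ\mathsf T(y\circ z)|_{\mathcal S}\leq|x|_{\mathcal S}|y|_{\mathcal S}|z|_{\mathcal S},\qquad\|x\circ\mathsf T(y\circ z)\|_2\leq\min\{\|x\|_2|y|_{\mathcal S},\ |x|_{\mathcal S}\|y\|_2\}\,|z|_{\mathcal S}.$$
The second bound gives \ref{N3}, and the two together give \ref{N2}. This proves Lemma~\ref{lem:norm}.

\section{Base Case and Induction Steps for Depth Two}
{\em Apart from the use of $\|\cdot\|_\di$, the main new point is Step 4, where the imbalance is bounded independently of the number of iterations.}

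\subsection{Initialization and Base Case}
Let $R^0=R(0)=\wh M+E^0$. By \eqref{eq:low}, $e:=\|E^0\|_\op\leq2\eps r\kappa\leq c_0\zeta$. We have $R^0\Psi=\Psi\Lambda$ with $\Lambda\succeq0.9I$, and the other eigenvalues of $R^0$ are at most $0.1$. The Davis--Kahan theorem gives $\|(I-\Phi\Phi^T)\Psi\|_2=O(e)$. The projection $\Pi=I-\Phi\Phi^T-J\Phi\Phi^TJ$ has $\|\Pi\|_\op\leq3$ and $\Pi\Psi=\Pi E^0\Psi\Lambda^{-1}$. Thus $\|\Pi\Psi\|_\di\leq4e(2+\|\Pi\Psi\|_\di)$, and so $\|\Pi\Psi\|_\di=O(e)$.

While $\|F_t\|_2\leq\sqrt\alpha$, \eqref{eq:crude} gives $\|R_t-R^0\|_2\leq n^2\alpha$ and $\|R_t\|_2\leq2\kappa$. By induction, $\|F_t\|_2\leq e^{2\kappa\eta t}\alpha\leq2\alpha^{9/10}$ for $t\leq t_0$. A telescoping sum then yields
$$\|F_{t_0}-(I+\eta R^0)^{t_0}F_0\|_2\leq2\eta t_0n^2\alpha^{19/10}\leq\alpha .$$
Let $L=(I+\eta\Lambda)^{t_0}\Psi^TG_0$, so that $\sigma_r(L)\geq(1+0.9\eta)^{t_0}\alpha/\chi$. Then
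$$\|F_{t_0}-[\Psi L\ \ 0]\|_2\leq2(1+0.1\eta)^{t_0}\alpha\leq2\chi\alpha^{1/(40\kappa)}\sigma_r(L)\leq n^{-10}\sigma_r(L).$$
It follows that $Y_{t_0}=\Psi(\Phi^T\Psi)^{-1}+O(n^{-10})$ and $\|A_{t_0}^{-1}\|_2\leq2/\sigma_r(L)\leq\alpha^{-2}$. Since $\Psi^TJ\Psi=0$, we obtain
\begin{equation}\label{eq:base}
\|Y_{t_0}^TJY_{t_0}\|_2+\|A_{t_0}^{-1}\|_2\|B_{t_0}\|_2=O(n^{-10}),\qquad\|\Xi_{t_0}\|_2\leq3\|B_{t_0}\|_2=O(\alpha^{9/10}).
\end{equation}
These bounds give \eqref{h:Y}--\eqref{h:J} at $t_0$. Finally $\ell(0)=\frac14\langle R^0,\wh M\rangle\leq r\kappa^2$, so $f(F_{t_0})\leq2r\kappa^2$.

\subsection{Induction Steps}
Assume the claims of Theorem~\ref{thm:ind} up to time $t$. We drop the index $t$ and write $+$ for $t+1$. By \eqref{eq:low} and \eqref{eq:crude},
\begin{equation}\label{eq:R}
R=\wh M-YPY^T+JYPY^TJ+E,\qquad\|E\|_\op\leq C\eps r\kappa+n^{-2}\leq c_0\zeta .
\end{equation}
Write $O_\di$ for errors in $\|\cdot\|_\di$. By \eqref{h:J} and $\kappa\zeta^2=c_0\zeta$,
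$$RY=\Phi\Sigma-J\Phi\Sigma K-YPY^TY+O_\di(c_0\zeta).$$
Since $Y^TY=I+O(\zeta^2)$, we get $A_+=XA$ with the invertible matrix
\begin{equation}\label{eq:X}
X=I+\eta\Phi^TRY=I+\eta(\Sigma-P)+O(\eta c_0\zeta).
\end{equation}

\noindent\textbf{Step 1: The Bound For $Y_+$.} We have $Y_+=Y+\eta(I-Y\Phi^T)RYX^{-1}$. Using $(I-Y\Phi^T)Y=0$, $X^{-1}=I+O(\eta\kappa)$ and $\eta\kappa^2\leq c_0$, this becomes
$$Y_+=Y-\eta(Y-\Phi)\Sigma-\eta J\Phi\Sigma K+O_\di(\eta c_0\zeta).$$
Its two components are
$$Z_+=Z(I-\eta\Sigma)+O_\di(\eta c_0\zeta),\qquad K_+=\tfrac12K(I-2\eta\Sigma)+\tfrac12(I-2\eta\Sigma)K+O(\eta c_0\zeta).$$
Hence $\|K_+\|_2+\|Z_+\|_\di\leq(1-\eta)\zeta+O(\eta c_0\zeta)\leq\zeta$.

\noindent\textbf{Step 2: The Bounds For $A_+$.} Let $S=\Sigma+c_0I-P\succeq0$. Expanding $P_+=XPX^T$ and using $\eta\kappa^3\leq c_0^2$,
\begin{align*}
S_+&=S-\eta(SP+PS)+2\eta c_0P+O(\eta c_0^2)\\
&=(1-2\eta c_0)(I-\eta P)S(I-\eta P)+2\eta c_0(S+P)+O(\eta c_0^2).
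\end{align*}
As $S+P\succeq I$, this is positive semidefinite for small $c_0$. Next let $\Gamma=A^{-1}A^{-T}$. By \eqref{eq:X}, $(X^TX)^{-1}\preceq(1-\eta)I+2\eta P$. Therefore $\Gamma_+=A^{-1}(X^TX)^{-1}A^{-T}\preceq(1-\eta)\Gamma+\eta I$. The same holds at the earlier steps, so
\begin{equation}\label{eq:gram}
\Gamma_{t'}\preceq(1-\eta)^{t'-s}\,\Gamma_s+I\qquad(t_0\leq s\leq t'\leq t+1).
\end{equation}
This proves \eqref{h:A}.

\noindent\textbf{Step 3: The Bound For $B_+$.} This step is void if $k=r$, and it is the only one that uses $t<T$. From $B_+=G_+\Theta+(I+\eta R)\Xi$ we get
$$\Theta_+=\Theta+\eta A_+^{-1}\Phi^TR\,\Xi,\qquad\Xi_+=\Xi+\eta(I-Y_+\Phi^T)R\,\Xi .$$
By \eqref{eq:R} and $\Phi^T\Xi=0$, we have $R\,\Xi=J\Phi(P-\Sigma)\Phi^TJ\,\Xi+O(c_0\|\Xi\|_2)$. Since $-\kappa I\preceq P-\Sigma\preceq c_0I$,
$$\|\Xi_+\|_2\leq(1+Cc_0\eta)\|\Xi\|_2,\qquad\|\Theta_+-\Theta\|_2\leq\eta\|A_+^{-1}\|_2\|\Xi\|_2 .$$
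For small $c_0$, the total growth of $\Xi$ up to time $T$ is at most $\alpha^{-1/20}$, so $\|\Xi_+\|_2\leq\alpha^{4/5}$. By \eqref{eq:gram}, $\|A_s^{-1}\|_2\leq(1-\eta)^{(s-t_0)/2}\|A_{t_0}^{-1}\|_2+1$. Summing the increments of $\Theta$ and using \eqref{eq:base} gives $\|\Theta_+\|_2\leq O(n^{-10})+\eta T\alpha^{4/5}$. Hence $\|B_+\|_2\leq O(\sqrt\kappa)\|\Theta_+\|_2+\|\Xi_+\|_2\leq n^{-2}$.

\noindent\textbf{Step 4: The Bound For $Y_+^TJY_+$.} By Steps 1--3 and \ref{N1}, both $n\|F\|_{2,\infty}^2$ and $n\|F_+\|_{2,\infty}^2$ are $O(\kappa\mu r)$. Also $\|R\|_2=O(\kappa)$. So the current step is a descent step by Lemma~\ref{lem:descent}, and
$$\sum_{s=t_0}^t\eta\|R_sG_s\|_\F^2\leq2f(F_{t_0})\leq4r\kappa^2 .$$
Because $RJ=-JR$, we have the identity $G_+^TJG_+=G^TJG+\eta^2(RG)^TJ(RG)$. Sum it from $t_0$ to $t$, and multiply by $A_+^{-T}$ on the left and $A_+^{-1}$ on the right. By \eqref{eq:gram},
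$$\|A_{t_0}A_+^{-1}\|_2^2\leq1+\|A_{t_0}\|_2^2\leq2,\qquad\|R_sG_sA_+^{-1}\|_2^2\leq(1-\eta)^{t+1-s}\|R_sY_s\|_2^2+\|R_sG_s\|_2^2 .$$
Consequently $\|Y_+^TJY_+\|_2\leq O(n^{-10})+O(\eta\kappa^2)+4\eta r\kappa^2\leq\zeta^2$. This completes the proof of Theorem~\ref{thm:ind}.

\section{Base Case and Induction Steps for Larger Depth}\label{sec:deep}
{\em Here the induction is on the number of singular values that have left the scale of the initialization. Their singular vectors are controlled in $\|\cdot\|_\di$. The remaining part of the product is compared with an explicit trajectory in the spectral norm. Letters introduced for depth two are reused.}

Suppose that Theorem~\ref{thm:det} fails for some $N$ and $\gamma$, with $C=\tau_*+1$ for the number $\tau_*$ defined below. Then there is a sequence of counterexamples along which $\eps\to0$, $\|U^TQV\|_2\to0$, and $n^{C'}\alpha\to0$ for every $C'$. Since $r,\kappa\leq1/\gamma$, we may assume that $r$ is constant and that the singular values converge. In this section $\sigma_1>\dots>\sigma_r=1$ denote their limits, and $o(1)$ refers to this sequence and is uniform in time. No constant depends on $n$.

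Let $S=\diag(W_NW_N^T,W_1^TW_1)$. The conservation law $W_{j+1}^TW_{j+1}=W_jW_j^T$ gives $S^N=\wh W^2$ and, as in \cite{ACH},
\begin{equation}\label{eq:sys}
\dot S=R\wh W+\wh WR,\qquad\frac{d}{dt}\wh W=\sum_{j=0}^{N-1}S^jRS^{N-1-j}.
\end{equation}
Here $R=\wt M-\wh W$, where $\wt M=\wh M+E$ and $E=H\circ(\wh M-\wh W)$. Let $s_1^N\geq s_2^N\geq\cdots$ be the singular values of $W$. The matrix $\wh W$ has orthonormal eigenvectors $\phi_j^+=\phi_j$ and $\phi_j^-=J\phi_j$ with eigenvalues $\pm s_j^N$, and $S\phi_j^\pm=s_j^2\phi_j^\pm$. If $s_i>0$ is simple, first order perturbation theory gives
\begin{equation}\label{eq:modes}
\dot s_i=s_i^{N-1}(\rho_i-s_i^N),\quad\rho_i:=\phi_i^T\wt M\phi_i,\qquad\dot\phi_i=\mathcal V_i(\wt M),
\end{equation}
where
$$\mathcal V_i(L):=\sum_{j\neq i}\sum_\pm g_{ij}^\pm\,\langle\phi_j^\pm,L\phi_i\rangle\,\phi_j^\pm,\qquad g_{ij}^\pm=\frac{s_i^N\pm s_j^N}{s_i^2-s_j^2}.$$
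There is no term along $\phi_i^-$, because $\langle J\phi_i,L\phi_i\rangle=0$ for every symmetric $L$ that anticommutes with $J$. We write $\phi_i^\star$ for the columns of $\Phi$.

\subsection{Initialization and Base Case}
First consider \eqref{eq:sys} for $2\times2$ matrices, with $R$ fixed to be the symmetrization of $\diag(1,0)$. Let $z=(\cos\theta,\sin\theta)^T$ and $z_\perp=(-\sin\theta,\cos\theta)^T$. Take $W=x^Nzz^T-y^Nz_\perp z_\perp^T$, and let both diagonal blocks of $S$ be $x^2zz^T+y^2z_\perp z_\perp^T$. Substitution shows that this solves \eqref{eq:sys} if
$$x'=x^{N-1}\cos^2\theta,\qquad y'=-y^{N-1}\sin^2\theta,\qquad\theta'=-\frac{x^N-y^N}{x^2-y^2}\sin\theta\cos\theta,$$
where the quotient is extended continuously to $x=y$. Start from $x=y=1$ and $\theta=\pi/4$, so that $W(0)=\left[\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right]$. Then $y$ and $\theta$ decrease, and $x'\geq x^{N-1}/2$. As $N\geq3$, $x$ blows up at a finite time $\tau_*$ that depends only on $N$. Moreover $(\log\tan\theta)'\leq-x^{N-2}\leq-(\log x)'$, so $\theta\to0$. Thus $z\to(1,0)^T$, and the $z_\perp$ terms of $(S,\wh W)$ have a limit at $\tau_*$. We call this limit the \emph{remnant}.

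A rotation within $o(1)$ of the identity moves the range of $QV$ into the orthogonal complement of the range of $U$. So there is an orthogonal $Q^\circ=Q+o(1)$ with $U^TQ^\circ V=0$. Let $u_i,v_i$ be the columns of $U,V$. Define block $i$ by the left basis $(u_i,Q^\circ v_i)$ and the right basis $(v_i,Q^{\circ T}u_i)$. These $r$ blocks are mutually orthogonal, and $Q^\circ$ acts on each as $\left[\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right]$.

Put $\tau_0=0$, $\tau_i=\tau_*/\sigma_i$ and $\tau_{r+1}=\infty$. For $0\leq m\leq r$ and $0\leq\tau<\tau_{m+1}$, define a pair of matrices $\X_m(\tau)$ as follows. On block $i\leq m$ it is the remnant. On block $i>m$ it is the above solution at time $\sigma_i\tau$. On the complement of the blocks it is $(I,\wh{Q^\circ})$. Then $\X_m$ solves \eqref{eq:sys} with $R$ replaced by the constant matrix
$$R^{(m)}=\sum_{i>m}\sigma_i\left(\phi_i^\star\phi_i^{\star T}-J\phi_i^\star\phi_i^{\star T}J\right).$$

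For the true flow, let $P_m$ be the orthogonal projection onto the complement of $\phi_1^\pm,\dots,\phi_m^\pm$. Define
$$\mathcal Y_m(t)=(\alpha^{-2}P_mS,\ \alpha^{-N}P_m\wh W),\qquad w_i=1+\sqrt n\left(\frac{\sqrt\alpha}{s_i}\right)^{1/(8\sigma_1)},\qquad b_i=\frac{\|\phi_i\|_\di}{w_i}.$$
The weight $w_i$ allows a singular vector to be coherent while its singular value is very small. The induction hypothesis at stage $m$ is that there is a time $t_m$ at which
\begin{subequations}
\begin{gather}
\alpha^{N-2}t_m\to\tau_m,\qquad\mathcal Y_m=\X_m(\tau_m)+o(1),\label{d:bg}\\
\phi_i=\phi_i^\star+o(1)\ \text{ and }\ b_i=O(1)\quad(i\leq m),\label{d:vec}\\
s_i^N=\sigma_i+o(1)\quad(i<m),\qquad s_m/\alpha\to\infty\ \text{ and }\ s_m\leq\sqrt\alpha .\label{d:val}
\end{gather}
\end{subequations}
For $m=0$ only \eqref{d:bg} is required, and it holds at $t_0=0$.

\subsection{Induction Steps}
Assume the hypothesis at stage $m\leq r$. Fix $\bar\tau\in(\tau_m,\tau_{m+1})$ and let $\bar t=\alpha^{2-N}\bar\tau$. Choose a constant $K$ such that $K^2-1$ bounds the first component of $\X_m$ on $[0,\bar\tau]$. Let $c_1>0$ be small in terms of the $\sigma_i$. We work on the maximal subinterval of $[t_m,\bar t]$, starting at $t_m$, on which $s_1>\dots>s_{m+1}$ and
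\begin{equation}\label{eq:boot}
\|\phi_i-\phi_i^\star\|_2\leq c_1\ \text{ and }\ b_i\leq\eps^{-1/4}\quad(i\leq m),\qquad s_{m+1}\leq K\alpha .
\end{equation}
Steps 1--4 improve each of these conditions strictly, so the subinterval is all of $[t_m,\bar t]$. Integrals are taken over the subinterval. Differential inequalities for locally Lipschitz functions hold almost everywhere.

\noindent\textbf{Step 1: The Bounds For $E$ and the Gaps.} As long as the $s_i$ are bounded, $s_iw_i=O(1)$. Then \eqref{eq:low}, \eqref{eq:crude} and \eqref{eq:boot} give
$$\|E\|_\op\leq C\eps\Big(1+\sum_{i\leq m}s_i^N\|\phi_i\|_\di^2\Big)+n^2(K\alpha)^N=o(1).$$
Let $\Delta=\frac13\min_{i\leq r}(\sigma_i-\sigma_{i+1})$. For small $c_1$ we get $|\rho_i-\sigma_i|<\Delta$ for $i\leq m$. The sign of $\dot s_i$ in \eqref{eq:modes} now shows that the following bounds persist:
$$|s_i^N-\sigma_i|\leq\Delta\quad(i<m),\qquad s_m(t_m)^N\leq s_m^N\leq\sigma_m+\Delta .$$
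In particular the $s_i$ do stay bounded, and $s_{i+1}\leq(1-c)s_i$ for all $i\leq m$. For such $i$ it follows that
\begin{equation}\label{eq:g}
0\leq g_{ij}^\pm-s_i^{N-2}\leq Cs_i^{N-2}\frac{s_j^2}{s_i^2}\quad(j>i),\qquad|g_{ij}^\pm|\leq Cs_j^{N-2}\ \text{ and }\ g_{ij}^-\geq s_i^{N-2}\quad(j<i).
\end{equation}
The top $r$ eigenpairs $(\wt\sigma_l,\psi_l)$ of $\wt M$ are simple and equal $(\sigma_l,\phi_l^\star)+o(1)$. From $\wt\sigma_l\psi_l=\wh M\psi_l+E\psi_l$ and \ref{N1} we also get $\|\psi_l\|_\di=O(1)$.

\noindent\textbf{Step 2: The Bound For the Path Length.} For $i\leq m$ let $d_i=\|\phi_i-\psi_i\|_2$ and $q_i=|\wt\sigma_i^{1/N}-s_i|$. Define
$$\omega=\sum_{i\leq m}s_i^{N-2}d_i,\qquad\xi=\sum_{i\leq m}s_i^{N-1}q_i,\qquad v=\max_{l\leq r}\|\dot E\psi_l\|_2 .$$
Perturbation theory gives $|\frac{d}{dt}\wt\sigma_l|+\|\dot\psi_l\|_2\leq Cv$. Let $L$ be any symmetric matrix having all $\psi_l$ and $J\psi_l$ as eigenvectors. For $j\leq m$, the component of $L\phi_j^\pm$ orthogonal to $\phi_j^\pm$ has norm at most $2\|L\|_2d_j$. Apply this to $\phi_i$ for the terms $j>i$ of $\mathcal V_i(L)$, and to $\phi_j^\pm$ for the terms $j<i$. With \eqref{eq:g}, this yields
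\begin{equation}\label{eq:V}
\|\mathcal V_i(L)\|_2\leq C\|L\|_2\,\omega,\qquad\text{and in particular}\quad\|\dot\phi_i\|_2\leq C\omega .
\end{equation}

\noindent\textbf{$\bullet$ Bounding $\omega$.} Let $\bar M=\sum_{l\leq r}\sigma_l(\psi_l\psi_l^T-J\psi_l\psi_l^TJ)$. Then $\bar M=\wt M+o(1)$, so \eqref{eq:V} gives $\dot\phi_l=\mathcal V_l(\bar M)+o(1)\omega$. For $i\leq m$, let $\Pi_i$ and $\bar\Pi_i$ project onto the spans of $\phi_1,\dots,\phi_i$ and of $\psi_1,\dots,\psi_i$. Define $h_i\geq0$ by
$$h_i^2=\sigma_1+\dots+\sigma_i-\tr(\bar M\Pi_i).$$
The gap $\sigma_i-\sigma_{i+1}$ of $\bar M$ and the Davis--Kahan theorem give, for small $c_1$,
$$h_i\asymp\|\Pi_i-\bar\Pi_i\|_\F\asymp\|(I-\Pi_i)\bar M\Pi_i\|_\F .$$
The eigenvalues of $\bar M$ are constant, so $\tr(\dot{\bar M}\bar\Pi_i)=0$ and $|\tr(\dot{\bar M}\Pi_i)|\leq Cvh_i$. For $l\leq i$, all coefficients $g_{lj}^\pm$ occurring in $(I-\Pi_i)\mathcal V_l(\bar M)$ are at least $s_i^{N-2}$, by \eqref{eq:g}. Therefore
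$$\tr(\bar M\dot\Pi_i)=2\sum_{l\leq i}\langle\dot\phi_l,(I-\Pi_i)\bar M\phi_l\rangle\geq2s_i^{N-2}\|(I-\Pi_i)\bar M\Pi_i\|_\F^2-o(1)\omega h_i .$$
It follows that $\dot h_i\leq-cs_i^{N-2}h_i+Cv+o(1)\omega$. With $h_0=0$ we have $d_i\leq C(h_i+h_{i-1})$, and hence $\omega\leq C\sum_is_i^{N-2}h_i$. Sum over $i$, integrate, and use $h_i(t_m)=o(1)$. This gives
\begin{equation}\label{eq:i1}
\int\omega\leq o(1)+C\int v .
\end{equation}

\noindent\textbf{$\bullet$ Bounding $\xi$.} Since $|\rho_i-\wt\sigma_i|\leq Cd_i$, \eqref{eq:modes} gives $\dot s_i=s_i^{N-1}(\wt\sigma_i-s_i^N)+O(\omega)$. Thus $|\dot s_i|\leq C(\xi+\omega)$ and $\dot q_i\leq-cs_i^{N-1}q_i+C(\omega+v)$. Integrating,
\begin{equation}\label{eq:i2}
\int\xi\leq C+C\int(\omega+v).
\end{equation}

\noindent\textbf{$\bullet$ Bounding $v$.} We have
$$-\dot E=2\sum_{i\leq m}H\circ\frac d{dt}(s_i^N\phi_i\phi_i^T)+H\circ\frac d{dt}(P_m\wh WP_m).$$
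By \ref{N3}, the $i$-th term contributes at most $C\eps\|\phi_i\|_\di(s_i^{N-1}|\dot s_i|+s_i^N\|\dot\phi_i\|_2)\leq C\eps^{3/4}(\xi+\omega)$ to $v$. The projection $P_m$ commutes with $S$ and $\wh W$, and $\|\dot P_m\|_2\leq C\omega$. So by \eqref{eq:sys}, the derivative of $P_m\wh WP_m$ is $O(\alpha^{2N-2}+\alpha^N\omega)$. Using \eqref{eq:crude} and $\bar t=O(\alpha^{2-N})$, we obtain
\begin{equation}\label{eq:i3}
\int v\leq o(1)\int(\xi+\omega)+o(1).
\end{equation}
Combining \eqref{eq:i1}--\eqref{eq:i3} gives
\begin{equation}\label{eq:length}
\int\omega=o(1),\qquad\int\xi=O(1).
\end{equation}
By \eqref{eq:V} and \eqref{d:vec}, $\phi_i=\phi_i^\star+o(1)$ throughout the subinterval for all $i\leq m$.

\noindent\textbf{Step 3: The Bound For $b_i$.} In $\mathcal V_i(\wt M)$, replace each $g_{ij}^\pm$ by $s_i^{N-2}$ and estimate the difference as in the proof of \eqref{eq:V}. This gives
$$\dot\phi_i=s_i^{N-2}(\wh M\phi_i+E\phi_i-\rho_i\phi_i)+\sum_{j\leq m}\sum_\pm O\left(\omega\min\{1,s_j^2/s_i^2\}\right)\phi_j^\pm+O\left(\omega s_{m+1}^2/s_i^2\right).$$
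The definition of the weights gives $\min\{1,s_j^2/s_i^2\}\,w_j\leq w_i$. It also gives $\sqrt n\,s_{m+1}^2/s_i^2\leq w_i$, because $s_{m+1}\leq\min\{s_i,\sqrt\alpha\}$. Moreover $\rho_i\geq2/3$ and $\|\wh M\phi_i\|_\di\leq3\sigma_1$. Hence
$$\frac d{dt}\|\phi_i\|_\di\leq s_i^{N-2}\left(3\sigma_1-\tfrac12\|\phi_i\|_\di\right)+C\omega w_i\Big(1+\max_{j\leq m}b_j\Big).$$
Since $\dot s_i/s_i\leq2\sigma_1s_i^{N-2}$, we have $\dot w_i\geq-\frac14s_i^{N-2}w_i$. So with $b=\max\{12\sigma_1,b_1,\dots,b_m\}$,
$$\dot b_i\leq s_i^{N-2}\left(3\sigma_1-\tfrac14b_i\right)+C\omega b,\qquad\text{and therefore}\quad\dot b\leq C\omega b .$$
By \eqref{eq:length}, $b\leq(1+o(1))\,b(t_m)=O(1)$. The final constant does not depend on $\bar\tau$.

\noindent\textbf{Step 4: The Bound For $\mathcal Y_m$.} Differentiate $P_mSP_m$ and $P_m\wh WP_m$, and pass to the time $\tau=\alpha^{N-2}t$. We find that $\mathcal Y_m$ solves \eqref{eq:sys} with $R$ replaced by $P_mRP_m$, up to additive terms containing $\dot P_m$. The pair $\mathcal Y_m$ is bounded by \eqref{eq:boot}, so these terms have total integral $O(\int\omega)=o(1)$. By Steps 1 and 2, $P_mRP_m=R^{(m)}+o(1)$. The right side of \eqref{eq:sys} is a matrix polynomial. It is therefore Lipschitz in the spectral norm on bounded sets, with a constant independent of $n$. Gronwall's inequality and \eqref{d:bg} give
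\begin{equation}\label{eq:track}
\mathcal Y_m(t)=\X_m(\alpha^{N-2}t)+o(1).
\end{equation}
In particular $s_{m+1}^2\leq(K^2-1+o(1))\alpha^2$. All conditions have now been improved, so Steps 1--4 hold on $[t_m,\bar t]$.

\noindent\textbf{Step 5: Passing to the Next Stage.} If $m\geq1$, then $\dot s_m\geq cs_m^{N-1}$ until $s_m^N$ reaches $\sigma_m/2$. By \eqref{d:val} this takes time $O(s_m(t_m)^{2-N})=o(\alpha^{2-N})$. Since $\rho_i=\sigma_i+o(1)$, \eqref{eq:modes} then brings $|s_i^N-\sigma_i|$ down to $o(1)$ at an exponential rate. Thus
\begin{equation}\label{eq:sat}
s_i^N=\sigma_i+o(1)\quad(i\leq m)\qquad\text{on the second half of }[t_m,\bar t].
\end{equation}

Suppose that $m<r$. The top eigenvalue of the second component of $\X_m(\bar\tau)$ is $x(\sigma_{m+1}\bar\tau)^N$. It is simple, with a gap independent of $n$, because $x$ is strictly increasing and the $\sigma_i$ are distinct. By \eqref{eq:track}, at time $\bar t$ the three quantities $s_{m+1}/\alpha$, $\phi_{m+1}$ and $\mathcal Y_{m+1}$ are within $o(1)$ of their counterparts for $\X_m(\bar\tau)$, for a suitable sign of $\phi_{m+1}$. As $\bar\tau\uparrow\tau_{m+1}$, these counterparts tend to $\infty$, $\phi_{m+1}^\star$ and $\X_{m+1}(\tau_{m+1})$, at rates independent of $n$.

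All of this holds for every fixed $\bar\tau<\tau_{m+1}$. By a diagonal argument, we may let $\bar\tau\uparrow\tau_{m+1}$ so slowly along the sequence that the errors at time $\bar t$ still tend to zero, $b\leq2b(t_m)$, and $s_{m+1}\leq\sqrt\alpha$. The last bound and \ref{N1} give $b_{m+1}\leq1$. Hence \eqref{d:bg}--\eqref{d:val} hold at stage $m+1$ with $t_{m+1}=\bar t$.

Finally let $m=r$ and $\bar\tau=\tau_*+1$. By \eqref{eq:length}, there is a time in the second half of $[t_r,\bar t]$ at which $\omega+\xi=O(\alpha^{N-2})$. At that time, \eqref{eq:sat} and Step 3 give, for all $i\leq r$,
$$\|\phi_i\|_\di=O(1),\qquad\|R\phi_i\|_2=\|\wt M\phi_i-s_i^N\phi_i\|_2\leq C(d_i+q_i)=O(\alpha^{N-2}).$$
The best rank-$r$ approximation $W'$ of $W$ satisfies $\|W-W'\|_2=O(\alpha^N)$. Apply \eqref{eq:crude}, and then Lemma~\ref{lem:local} to $W'$ with $Y=[\phi_1\cdots\phi_r]$. We get $\|W-M\|_\F=O(\alpha^{N-2}+n^2\alpha^N)$, which is eventually at most $\sqrt\alpha$. This contradicts the choice of the sequence and proves Theorem~\ref{thm:det}.

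\section{Conclusion}
We have shown that unregularized factorizations of every depth complete an incoherent low rank matrix exactly as the initialization vanishes, at a sampling rate independent of the initialization. Several questions remain. For depth two, the powers of $r$ and $\kappa$ are unlikely to be optimal, and initializations of moderate size are not covered. For larger depth, the proof needs distinct singular values, an orthogonal initialization and continuous time, and its constant is not explicit. In particular, it does not explain why deeper factorizations need fewer samples in experiments.

\begin{thebibliography}{99}\small
\bibitem{AMA} P.-A. Absil, R. Mahony and B. Andrews, \emph{Convergence of the iterates of descent methods for analytic cost functions}, SIAM J. Optim., 2005.
\bibitem{ACH} S. Arora, N. Cohen and E. Hazan, \emph{On the optimization of deep networks: implicit acceleration by overparameterization}, ICML, 2018.
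\bibitem{ACHL} S. Arora, N. Cohen, W. Hu and Y. Luo, \emph{Implicit regularization in deep matrix factorization}, NeurIPS, 2019.
\bibitem{BLM} M. Bayati, M. Lelarge and A. Montanari, \emph{Universality in polytope phase transitions and message passing algorithms}, Ann. Appl. Probab., 2015.
\bibitem{CLY} J.-F. Cai, X. Lu and J. You, \emph{Near-optimal nonconvex matrix completion}, arXiv:2609.17048, 2026.
\bibitem{CR} E. Cand\`es and B. Recht, \emph{Exact matrix completion via convex optimization}, Found. Comput. Math., 2009.
\bibitem{DC} L. Ding and Y. Chen, \emph{Leave-one-out approach for matrix completion: primal and dual analysis}, IEEE Trans. Inform. Theory, 2020.
\bibitem{Gissin} D. Gissin, S. Shalev-Shwartz and A. Daniely, \emph{The implicit bias of depth: how incremental learning drives generalization}, ICLR, 2020.
\bibitem{Gun} S. Gunasekar, B. Woodworth, S. Bhojanapalli, B. Neyshabur and N. Srebro, \emph{Implicit regularization in matrix factorization}, NeurIPS, 2017.
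\bibitem{Hariri} E. Hariri, \emph{Optimal matrix completion}, arXiv:2611.40571, 2026.
\bibitem{JN} P. Jain and P. Netrapalli, \emph{Fast exact matrix completion with finite samples}, COLT, 2015.
\bibitem{LMZ} Y. Li, T. Ma and H. Zhang, \emph{Algorithmic regularization in over-parameterized matrix sensing and neural networks with quadratic activations}, COLT, 2018.
\bibitem{LLL} Z. Li, Y. Luo and K. Lyu, \emph{Towards resolving the implicit bias of gradient descent for matrix factorization: greedy low-rank learning}, ICLR, 2021.
\bibitem{MWCC} C. Ma, K. Wang, Y. Chi and Y. Chen, \emph{Implicit regularization in nonconvex statistical estimation}, Found. Comput. Math., 2020.
\bibitem{MF} J. Ma and S. Fattahi, \emph{Convergence of gradient descent with small initialization for unregularized matrix completion}, COLT, 2024.
\bibitem{RC} N. Razin and N. Cohen, \emph{Implicit regularization in deep learning may not be explainable by norms}, NeurIPS, 2020.
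\bibitem{RS} G.-C. Rota and G. Strang, \emph{A note on the joint spectral radius}, Indag. Math., 1960.
\bibitem{SSX} M. Soltanolkotabi, D. St\"oger and C. Xie, \emph{Implicit balancing and regularization: generalization and convergence guarantees for overparameterized asymmetric matrix sensing}, COLT, 2023.
\bibitem{SS} D. St\"oger and M. Soltanolkotabi, \emph{Small random initialization is akin to spectral learning}, NeurIPS, 2021.
\bibitem{Tropp} J. Tropp, \emph{User-friendly tail bounds for sums of random matrices}, Found. Comput. Math., 2012.
\bibitem{WW} T. Wang and K. Wei, \emph{Leave-one-out analysis for nonconvex robust matrix completion with general thresholding functions}, arXiv:2407.19446, 2024.
\bibitem{Wind} J. Wind, \emph{Asymmetric matrix sensing by gradient descent with small random initialization}, preprint, 2023.
\bibitem{Yan} H. Yan, Y. Cao, Y. Tong, Q. Zhang, C. Lu, X. Hu and B. Zhou, \emph{Achieving order-optimal matrix completion via nuclear norm minimization}, arXiv:2612.05894, 2026.
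\bibitem{Zhang25} X. Zhang, S. Chen, J. Li, X. Pang and M. Gong, \emph{Global convergence analysis of vanilla gradient descent for asymmetric matrix completion}, arXiv:2508.09685, 2025.
\end{thebibliography}

\appendix
\section{Supplementary Proofs}\label{app}

\subsection{Proof for Lemma~\ref{lem:local}}
Let $D=M-W$. The rows of $(I-UU^T)D$ lie in the range of $\bar V$, so
$$D=UD_1^T+D_2\bar V^T,\qquad D_1=D^TU,\quad D_2=(I-UU^T)D\bar V(\bar V^T\bar V)^{-1}.$$
Both $D_1$ and $D_2$ have Frobenius norm at most $2\|D\|_\F$. The projections $(I\pm J)/2$ do not increase $\|\cdot\|_\di$. Hence the columns of $U$, $\bar U$ and $\bar V$, padded with zeros, have $\di$-norm at most $\sqrt2\,b$. Applying \ref{N3} to each rank-one term of $\wh D$ gives $\|(H\circ\wh D)z\|_2\leq C\eps b\sqrt r\,\|D\|_\F\|z\|_\di$. So $\mathcal E=p^{-1}\Po(D)-D$ satisfies
$$\|\mathcal E^TU\|_\F+\|\mathcal E^T\bar U\|_\F+\|\mathcal E\bar V\|_\F\leq C\eps rb^2\|D\|_\F .$$
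The first two inequalities of the lemma follow from $2\ell(W)=\|D\|_\F^2+\langle\mathcal E^TU,D_1\rangle+\langle\mathcal E\bar V,D_2\rangle$. For the third, the decomposition of $D$ gives
$$\|D\|_\F\leq\|D^T\bar U\|_\F+2\|D\bar V\|_\F+\|U-\bar U\|_2\|D\|_\F .$$
Now use $\sqrt2\,R(W)Y=[(D+\mathcal E)\bar V;(D+\mathcal E)^T\bar U]$ and absorb the small multiples of $\|D\|_\F$.

\subsection{Proof for Lemma~\ref{lem:descent}}
Let $\mathcal M$ be the symmetrization of $(\delta_{ij}/p)$. Put $\Delta=F_+-F=\eta RF$ and $\bar F=(F+F_+)/2$. Then $D:=F_+F_+^T-FF^T=\bar F\Delta^T+\Delta\bar F^T$, and
$$f(F_+)=f(F)-\tfrac12\langle R,D\rangle+\tfrac14\sum_{i,j}\mathcal M_{ij}D_{ij}^2 .$$
Here $\frac12\langle R,D\rangle=\eta^{-1}\|\Delta\|_\F^2+\frac12\langle R\Delta,\Delta\rangle$. The row sums of $\mathcal M$ are at most $2n$, so the last term is at most $2n\|\bar F\|_{2,\infty}^2\|\Delta\|_\F^2$. The hypothesis therefore gives $f(F_+)\leq f(F)-\|\Delta\|_\F^2/(2\eta)$.

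\subsection{Proof for Lemma~\ref{lem:loj}}
This is the classical argument of \L{}ojasiewicz; see \cite{AMA}. His inequality states that near each zero of $f$ there are $c>0$ and $\theta\in(0,1)$ with $\|\nabla f\|\geq cf^{1-\theta}$. By compactness, one pair $(c,\theta)$ works at all points within distance $\rho$ of $\mathcal B$ where $f\leq f_0$, if $f_0$ is small. In this region, as long as $f>0$, the flow satisfies $-\frac d{dt}f^\theta\geq c\theta\|\dot x\|$. By concavity, a descent step satisfies
$$f(x)^\theta-f(x_+)^\theta\geq\theta f(x)^{\theta-1}\cdot\tfrac\eta2\|\nabla f(x)\|^2\geq\tfrac{c\theta}2\|x_+-x\| .$$
If $f=0$, the trajectory stops. So the length traveled from the starting point $x$, up to and including a first exit from the ball of radius $\rho$ around it, is at most $2f(x)^\theta/(c\theta)$. For small $f_0$ this is less than $\rho$. Hence no exit occurs, and the bound holds for the whole trajectory.

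\end{document}
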